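\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hV}{\widehat V}

\title{Parabolic subgroups and their cosets in Shephard groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shephard groups are obtained from Artin groups by prescribing the orders of the standard generators.
They include Coxeter groups, Dyer groups, Artin groups and truncated braid groups.
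We prove that in every Shephard group any intersection of parabolic subgroups is parabolic, and we determine the normalizers and the conjugacy classes of parabolic subgroups.
We also prove that pairwise intersecting cosets of standard parabolic subgroups have a common element, and that every cycle of four such cosets comes from a commutation relation.
For Artin groups the last statement contains Huang's labeled four-cycle conjecture.

\smallskip\noindent
{\bf AMS Subject Classification\ \ } Primary: 20F36, 20F55. Secondary: 20F65.

\smallskip\noindent
{\bf Keywords\ \ } Shephard groups, Artin groups, Dyer groups, parabolic subgroups, ribbons.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Coxeter groups and Artin groups are defined by the same braid relations, and they differ only in the order of their generators.
If each generator is given an order of its own, one obtains the \emph{Shephard groups}.
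Among them are the graph products of cyclic groups, the symmetry groups of regular complex polytopes, and the truncated braid groups $B_n/\langle\!\langle\sigma_1^p\rangle\!\rangle$.
The \emph{Dyer groups} are the Shephard groups in which the braid relations of length at least $3$ involve only involutions.

Paris--Soergel \cite{PS} ask how far the properties shared by Coxeter groups and right-angled Artin groups extend, and they prove that the parabolic subgroups of a finitely generated Dyer group are closed under intersection.
This generalizes a classical theorem on Coxeter groups (see Solomon \cite{Sol}) and a theorem of Duncan--Kazachkov--Remeslennikov \cite{DKR}.
They also point to the same statement for Artin groups as a central problem.
It was established for Artin groups of spherical type by Cumplido--Gebhardt--Gonz\'alez-Meneses--Wiest \cite{CGGW} and for those of large type by Cumplido--Martin--Vaskou \cite{CMV}, and a proof for all Artin groups has recently been announced by OpenAI \cite{OAI}.

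This leads to the following question.
Does the theory of parabolic subgroups depend on the orders of the generators at all?

Statements on intersections do not pass to quotients, so the case of Artin groups does not answer it.
Much more basic properties are in fact listed as open by Piedade--Scrimshaw--Tranchida \cite{PST}: that a standard parabolic subgroup has the expected presentation, that two standard parabolic subgroups have the expected intersection, and that the coset geometry is flag-transitive.
Some special cases are treated in \cite{PST} and by Goldman \cite{Gol1,Gol2}.

We show that the orders play no role.
The three properties above hold in every Shephard group (Theorem \ref{thm:standard}).
Our main result computes the intersection of two arbitrary parabolic subgroups (Theorem \ref{thm:main}).
It implies that any intersection of parabolic subgroups is parabolic (Corollary \ref{c:inter}).
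It also gives the normalizers and the conjugacy classes of parabolic subgroups (Corollary \ref{c:norm}), in the form found by Deodhar \cite{Deo} for Coxeter groups and by Paris \cite{Par} and Godelle \cite{God} for some families of Artin groups.
We make no use of \cite{OAI}.

Our second result says that four cosets of standard parabolic subgroups can intersect cyclically only because of a commutation relation (Theorem \ref{thm:four}).
For Artin groups whose Coxeter diagram is a tree this yields the labeled four-cycle condition (Corollary \ref{c:huang}), which Huang \cite{Hua1,Hua2} conjectured and proved in several cases.

Both results come from a study of shortest segments between parabolic subcomplexes of the Deligne complex.
We therefore need this complex to be CAT(0).
This is known for Coxeter groups (Moussong \cite{Mou}) and for some other Shephard groups \cite{Gol1,Gol2}.
For Artin groups it was conjectured by Charney--Davis \cite{CD}, and Allcock \cite{All} reduced it to a conjecture on branched covers of $\C^n$ (see also Panov--Petrunin \cite{PP}).
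We give a complete proof of what we need, by shrinking these covers along the family of flat metrics of Couwenberg--Heckman--Looijenga \cite{CHL}.
The curvature bound alone gives no information on intersections in spherical type, where the Deligne complex has a fixed point.
There we use the deformation itself, in place of Garside theory.

Section \ref{sec2} contains the definitions, the statements and the proofs of the corollaries.
The deformation is constructed in Section \ref{sec3} and applied to branched covers in Section \ref{sec4}.
Section \ref{sec5} studies the Deligne complex and proves the two theorems on cosets.
The main theorem is proved in Section \ref{sec6}.

\section{Definitions and statements}\label{sec2}

We write $[a,b]_m$ for the product $aba\cdots$ with $m$ factors.

\begin{defin}
Let $S$ be a finite set.
For distinct $s,s'\in S$ let $m(s,s')=m(s',s)\in\N_{\ge2}\cup\{\infty\}$.
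Let $f:S\to\N_{\ge2}\cup\{\infty\}$ satisfy $f(s)=f(s')$ whenever $m(s,s')$ is odd.
The associated \emph{Shephard group} is
\[
G=\langle S\mid s^{f(s)}=1,\ [s,s']_{m(s,s')}=[s',s]_{m(s,s')}\rangle,
\]
where the relations involving $\infty$ are omitted.
Replacing $f$ by the constant $2$ or $\infty$ gives the associated Coxeter group $W$ or Artin group $A$.
\end{defin}

Let $Y\subset S$.
We denote by $G(Y)$ the Shephard group defined by the restrictions of $m$ and $f$ to $Y$, and by $G_Y$ the subgroup of $G$ generated by $Y$.
The conjugates of the groups $G_Y$ are the \emph{parabolic subgroups}, and $gG_Y$ is a \emph{standard coset} of \emph{type} $Y$.
The set $Y$ is \emph{spherical} if $W_Y$ is finite; the group $G_Y$ may still be infinite.
The \emph{Coxeter diagram} is the graph on $S$ whose edges are the pairs with $m(s,s')\neq2$, and the \emph{components} of $Y$ are taken in this graph.
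We set $Y^\perp=\{s\in S\setminus Y\mid m(s,y)=2\text{ for all }y\in Y\}$.

The first statement is proved in Section \ref{sec5}.
For Artin groups it is due to van der Lek \cite{Lek} and Godelle--Paris \cite{GP}.

\begin{thm}\label{thm:standard}
Let $G$ be a Shephard group and let $Y,Y'\subset S$.
\begin{enumerate}
\item The natural map $G(Y)\to G_Y$ is an isomorphism.
\item $G_Y\cap G_{Y'}=G_{Y\cap Y'}$.
\item Finitely many standard cosets which intersect pairwise have a common element.
\end{enumerate}
\end{thm}

For $T$ spherical, let $\Delta_T\in G$ be the element spelled by a reduced expression of the longest element of $W_T$.
Conjugation by $\Delta_T$ induces a permutation of $T$ which does not depend on $f$ (see Deligne \cite{Del}).

\begin{defin}
Let $T$ be spherical, let $Z\subset T\cup T^\perp$, and let $g=\Delta_T^{\pm1}$.
Then $Z'=g^{-1}Zg$ is contained in $S$, and $g$ is called an \emph{elementary ribbon} from $Z$ to $Z'$.
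A \emph{ribbon} from $Z_0$ to $Z_k$ is a product $g_1\cdots g_k$, $k\ge0$, where $g_j$ is an elementary ribbon from $Z_{j-1}$ to $Z_j$.
\end{defin}

Here is our main result.
Its analogue for Dyer groups is \cite[Lemma 6.1]{PS}.

\begin{thm}\label{thm:main}
Let $G$ be a Shephard group, let $Y,Y'\subset S$, and let $g\in G$.
There exist $Z\subset Y$, $Z'\subset Y'$ and a ribbon $g_0\in G_Y\,g\,G_{Y'}$ from $Z$ to $Z'$ such that
\[
G_Y\cap g_0G_{Y'}g_0^{-1}=G_Z.
\]
In particular $G_Y\cap gG_{Y'}g^{-1}$ is conjugate to $G_Z$ by an element of $G_Y$.
\end{thm}

\begin{corl}\label{c:inter}
In a Shephard group, any intersection of parabolic subgroups is a parabolic subgroup.
Hence every subset lies in a smallest parabolic subgroup.
\end{corl}

\begin{proof}
Finite intersections are parabolic by Theorem \ref{thm:main}.
Given a family, choose among its finite intersections one which is conjugate to $G_Y$ with $|Y|$ minimal.
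By the theorem, intersecting it with another member of the family does not change it.
\end{proof}

\begin{corl}\label{c:norm}
Let $G$ be a Shephard group and let $Y,Y'\subset S$.
\begin{enumerate}
\item We have $gG_{Y'}g^{-1}=G_Y$ if and only if $g\in G_Yg_0$ for some ribbon $g_0$ from $Y$ to $Y'$.
\item $G_Y$ and $G_{Y'}$ are conjugate in $G$ if and only if $W_Y$ and $W_{Y'}$ are conjugate in $W$.
\item If $S$ is connected and not spherical, then the center of $G$ is trivial.
\end{enumerate}
\end{corl}

\begin{proof}
If $gG_{Y'}g^{-1}=G_Y$, then $Z=Y$ and $Z'=Y'$ in Theorem \ref{thm:main}, by Theorem \ref{thm:standard}.
This gives (1).
Part (2) follows because the existence of a ribbon does not depend on $f$.
In (3), every elementary ribbon from $Y=S\setminus\{s\}$ has $T\subset Y$, so $G_Y$ is its own normalizer.
The center therefore lies in $\bigcap_sG_{S\setminus\{s\}}=\{1\}$.
\end{proof}

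Theorem \ref{thm:standard}\,(3) describes the cycles of three standard cosets.
The next result, also proved in Section \ref{sec5}, describes the cycles of four.

\begin{thm}\label{thm:four}
Let $C_1,\dots,C_4$ be standard cosets of types $Y_1,\dots,Y_4$ in a Shephard group $G$, with $C_i\cap C_{i+1}\neq\emptyset$ for all $i\in\Z/4\Z$.
Then there exist $U_1\subset Y_1\cap Y_3$, $U_2\subset Y_2\cap Y_4\cap U_1^\perp$, and elements $g\in G$, $g_1\in G_{U_1}$, $g_2\in G_{U_2}$ such that
\[
g\in C_4\cap C_1,\qquad gg_1\in C_1\cap C_2,\qquad gg_1g_2\in C_2\cap C_3,\qquad gg_2\in C_3\cap C_4.
\]
\end{thm}

The \emph{coset complex} of $G$, called the Artin complex when $G=A$, has as vertices the cosets $gG_{S\setminus\{s\}}$.
Such a vertex has \emph{label} $s$, and two distinct vertices are adjacent when they intersect.
Huang's conjecture is the following statement for Artin groups whose Coxeter diagram is a tree, with $s$ only required to lie in the subtree spanned by the $s_i$.

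\begin{corl}\label{c:huang}
Let $C_1,\dots,C_4$ be an induced $4$-cycle in the coset complex of a Shephard group, with labels $s_1,\dots,s_4$.
Every path from $s_1$ to $s_2$ in the Coxeter diagram contains an element $s$ such that some vertex of label $s$ is adjacent to all the $C_i$.
\end{corl}

\begin{proof}
Apply Theorem \ref{thm:four}.
We have $s_1\in U_2$, since otherwise $gg_2\in C_1\cap C_3$.
Similarly $s_2\in U_1$.
As $U_2\subset U_1^\perp$, the path contains some $s\notin U_1\cup U_2$.
The coset $gG_{S\setminus\{s\}}$ meets every $C_i$, and it differs from $C_i$ because it meets $C_{i+2}$.
\end{proof}

\section{A family of flat metrics}\label{sec3}

In this section and the next $W$ is finite and irreducible of rank $n$, and we argue by induction on $n$.
The goal of this section is Proposition \ref{p:flow}.

Let $V=\C^n$ be the complexified reflection representation and let $M$ be the complement of the mirrors, so that $A=\pi_1(M/W)$ (Brieskorn \cite{Bri}).
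For a mirror $H$, let $\alpha_H$ be a linear equation of $H$ and let $\pi_H$ be the orthogonal projection onto $H^\perp$.
Set $k_H=1-2/f(s)\in[0,1]$, where $s\in S$ is conjugate to the reflection in $H$.
By Schur's lemma $\sum_Hk_H\pi_H=\beta\,\id$ for some $\beta\ge0$.
Set
\[
\omega=\sum_Hk_H\frac{d\alpha_H}{\alpha_H}\otimes\pi_H,\qquad
\nabla=d-t\omega,\qquad b=t\beta,\qquad a=1-b,\qquad I=\{t\in[0,1]\mid a>0\}.
\]
The \emph{Dunkl connection} $\nabla$ on $TM$ is $W$-invariant, torsion free and flat \cite[Section 2]{CHL}, so it has a holonomy representation of $A$.
If $z$ is the position vector field, then $\omega(v)z=\omega(z)v=\beta v$.
Thus $E=z/a$ satisfies $\nabla_vE=v$, parallel vector fields are homogeneous of degree $b$, and a parallel Hermitian form satisfies $h_{cz}=|c|^{-2b}h_z$.

We distinguish three cases.
In the \emph{monomial case} the mirrors with $k_H>0$ are pairwise orthogonal.
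This includes $n=1$ and $f\equiv2$.
We then choose orthonormal coordinates in which these mirrors, if there are any, are the coordinate hyperplanes, and we set $h=\sum_j|z_j|^{-2b}|dz_j|^2$.
For $t\in I$ this form is parallel and the holonomy is irreducible and non-trivial.
Otherwise we are in the \emph{elliptic case} if $\beta<1$, and in the \emph{collapsing case} if $\beta\ge1$.
In the collapsing case $I=[0,t_0)$ with $t_0=1/\beta$.
Until Proposition \ref{p:ineq} we exclude the monomial case.

Let $p\in V\setminus\{0\}$.
Write $V=V_0\oplus V_1\oplus\dots\oplus V_l$, where $V_0$ is fixed by the stabilizer $W_p$ and the other $V_i$ are the reflection representations of its irreducible factors.
Objects attached to $V_i$ carry the index $i$.
We have $\beta_i<\beta$.
Indeed, equality would force $H^\perp\subset V_i$ or $H^\perp\subset V_i^\perp$ whenever $k_H>0$.
But these mirrors are either all the mirrors or they form one of the irreducible arrangements $D_n\subset B_n$ ($n\ge3$), $D_4\subset F_4$, $I_2(m)\subset I_2(2m)$ ($m\ge3$).
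Hence $\bar I\subset I_i$.
Let $\nabla^p=d-t\omega^p$ be the connection defined by the mirrors through $p$ alone.

The next two lemmas are essentially contained in \cite{CHL}.
We prove them because we need the dependence on $t$.

\begin{lem}\label{l:chart}
There are $W_p$-equivariant biholomorphisms $\psi_t$, analytic in $t\in\bar I$ and defined on a fixed neighborhood of $p$, which fix $p$, are tangent to the identity there, and carry $\nabla$ to $\nabla^p$.
\end{lem}

\begin{proof}
Set $y=z-p$ and $\omega'=t(\omega-\omega^p)$, which is holomorphic near $p$.
The endomorphism $R=t\omega^p(y)$ is $0$ on $V_0$ and $b_i\in[0,1)$ on $V_i$.
So $j-\operatorname{ad}R$ and $j-R$ are invertible for all integers $j\ge1$.
Therefore $\partial_yU=[R,U]-U\omega'(y)$ has a unique holomorphic solution with $U(p)=\id$.
The form $\Theta=dU-t\omega^pU+tU\omega$ vanishes on $y$, so flatness gives $\mathcal L_y\Theta=[R,\Theta]-\Theta\omega'(y)$.
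Its homogeneous components have degree at least $1$, hence $\Theta=0$.
This means that $U\nabla=\nabla^pU$.

Since $R$ commutes with $\omega^p$, the endomorphism $U^{-1}(1-R)U$ is parallel.
It is the covariant derivative of
\[
\Xi=a^{-1}U^{-1}\big((1-R)Uz-p\big).
\]
There is no pole at $a=0$, because the bracket is then $\nabla^p$-parallel, holomorphic and zero at $p$, hence zero.
As $\nabla\nabla\Xi=0$, the flow of $\Xi$ preserves $\nabla$.
Comparing linear terms in $\nabla_y\Xi=U^{-1}(1-R)Uy$ gives $\Xi=y+O(|y|^2)$.
By Poincar\'e's linearization theorem there is a unique $\psi_t$ tangent to the identity which carries $\Xi$ to $y$.
It is analytic in $t$, and it is equivariant by uniqueness.
The connection $\psi_{t*}\nabla$ is invariant under dilations about $p$, and its rescalings tend to $\nabla^p$.
So it equals $\nabla^p$.
\end{proof}

We call $\psi_t$ the \emph{chart} at $p$.

\begin{lem}\label{l:form}
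There is a $W$-invariant parallel Hermitian form $h=h_t$ on $M$, analytic in $t\in\bar I$ and standard for $t=0$.
For $t\in I$ it is positive definite and the holonomy is irreducible.
In the collapsing case $h_{t_0}$ is positive semidefinite with kernel $\C z$.
\end{lem}

\begin{proof}
Take a base point in the real chamber.
By the chart at a generic point of a wall, $s\in S$ has holonomy $1+(e^{i\theta_s}-1)P_s$, where $\theta_s=\pi(1-tk_s)\in(0,\pi]$ and $P_s=\ell_s(\cdot)\,\varepsilon_s$ is a real projection of rank one, analytic in $t$.
Let $m=m(s,s')$.
If $m=2$, then $P_sP_{s'}=0$.
If $m\ge3$ and $t$ is small, then $s$ and $s'$ act irreducibly on $\C\varepsilon_s+\C\varepsilon_{s'}$.
So $(ss')^m$ is scalar on this plane, and the ratio of the eigenvalues of $ss'$ is constant.
By analyticity we get, for all $t\in\bar I$, the classical formula
\[
\ell_s(\varepsilon_{s'})\,\ell_{s'}(\varepsilon_s)
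=\frac{\cos\frac{\theta_s-\theta_{s'}}2+\cos\frac{2\pi}m}{2\sin\frac{\theta_s}2\sin\frac{\theta_{s'}}2}>0 .
\]
The diagram is a tree, so we can scale the $\varepsilon_s$ to make the matrix $(\ell_s(\varepsilon_{s'}))$ symmetric with non-positive off-diagonal entries.

The $\varepsilon_s$ form a basis.
Indeed, for $t>0$ a covector killing all of them extends to a parallel $1$-form on $M$.
This form is holomorphic at the generic points of the mirrors, hence on $V$, and its coefficients have degree $-b<0$.
So it is zero.
Now $h(\cdot,\varepsilon_s)=\ell_s$ defines an invariant Hermitian form, whose kernel is the space of invariant vectors.
The loop $\theta\mapsto e^{i\theta}z$ has holonomy $e^{\pm2\pi ib}$, so this kernel is zero for $0<b<1$.
By continuity $h>0$ for $t\in I$, and irreducibility follows since the diagram is connected.
At $t_0$ the field $z$ is parallel, and the kernel has dimension at most one by the Perron--Frobenius theorem.
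\end{proof}

Set $r^2=h(E,E)$.
In the chart at $p$ the local holonomy is trivial on $V_0$, and the other $V_i$ are distinct non-trivial irreducible representations.
Hence
\begin{equation}\label{e:product}
h=h^0\oplus\bigoplus_{i\ge1}c_ih^i,\qquad E=E^0+\sum_{i\ge1}E^i,\qquad r^2=h^0(E^0,E^0)+\sum_{i\ge1}c_ir_i^2 .
\end{equation}
Here $h^0$ is a constant form on $V_0$, $E^0$ is a translate of the position field of $V_0$, and $h^0$ and $c_i>0$ are analytic in $t\in\bar I$.
By induction and homogeneity, $r$ is comparable to $|z|^a$, and on bounded sets $h$ dominates a multiple of the standard form.
Both bounds are locally uniform in $t\in I$.
Let $h'$ be the sum of the standard form on $V_0$ and the $h^i$.

\begin{lem}\label{l:bounded}
Let $\mathcal T$ be a holomorphic $W_p$-invariant tensor field near $p$ with exactly one contravariant index.
Then $|\mathcal T|_{h'}$ is bounded near $p$.
If $\mathcal T$ is a vector field, its $V_i$-component has norm $O(r_i)$ for $i\ge1$.
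These bounds are uniform for $t\in\bar I$ and for $\mathcal T$ in a bounded family.
\end{lem}

\begin{proof}
Near a generic point of a mirror $H$, the form $h'$ is comparable to $|dz|^2+|\alpha_H|^{-2tk_H}|d\alpha_H|^2$.
The only components of $\mathcal T$ which it magnifies have tangential arguments and normal value.
They are odd under the reflection, hence $O(|\alpha_H|)$, so $|\mathcal T|_{h'}$ is bounded near such a point.
Since $h'$ is flat, $|\mathcal T|^2_{h'}$ is plurisubharmonic off the mirrors.
Cover a neighborhood of $p$ by parallel complex discs whose boundaries lie in a compact set disjoint from the mirrors.
The maximum principle on the generic discs gives the first assertion.
The component $\mathcal T^i$ of a vector field vanishes for $z_i=0$.
So the second assertion follows by homogeneity from the first, applied to the bounded family $z_i\mapsto\epsilon^{-1}\mathcal T^i(\dots,\epsilon z_i,\dots)$.
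\end{proof}

The following inequality drives the deformation.
The vanishing argument in Step 1 is of the kind used by Deligne--Mostow \cite{DM} to compute signatures.

\begin{prop}\label{p:ineq}
In all three cases, for $t\in I$ and $v\in TM$,
\[
|h(\omega(v)v,E)|\le\frac\beta a\,h(v,v).
\]
\end{prop}

\begin{proof}
In the monomial case this is the triangle inequality.
Otherwise, by continuity, we may assume that $t>0$, that $v\in M$, and that the line $\zeta\mapsto z+\zeta v$ meets the mirrors at distinct points $\zeta_H$.
Let $\varphi(\zeta)=r^2$ and $\sigma(\zeta)=h(v,v)$ along this line.
Then $\partial\varphi=h(v,E)$, so
\[
\partial\bar\partial\varphi=\sigma,\qquad\partial^2\varphi=-t\,h(\omega(v)v,E).
\]
Both functions are $O(|\zeta|^{-2b})$ at infinity.
By \eqref{e:product}, near $\zeta_H$ we have $\varphi=|F_0|^2+|\zeta-\zeta_H|^{2-2tk_H}|F_1|^2$ with $F_0,F_1$ holomorphic.
So $\varphi\in W^{2,1}_{\rm loc}(\C)$.
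We must show that $|\partial^2\varphi|\le\frac ba\sigma$.

\emph{Step 1: away from the $\zeta_H$, the fractional Laplacian $(-\Delta)^a\sigma$ is non-negative.}
We check this at an arbitrary point, taken as the origin.
On $\C\setminus\{0,\zeta_H\}$ give the trivial bundle with fiber $V$ the flat connection $\tilde\nabla=\nabla-a\,d\zeta/\zeta$ and the parallel metric $\tilde h=|\zeta|^{-2a}h$.
This metric is locally bounded below on $\C$ and comparable to $|\zeta|^{-2}$ at infinity.
So a square integrable holomorphic $1$-form is entire, and then zero.
By Weyl's lemma the forms $\tilde\nabla^{1,0}\phi$, with $\phi$ smooth and compactly supported, are therefore dense among the square integrable $(1,0)$-forms.

For a closed square integrable $1$-form $\eta$ set $q(\eta)=\|\eta^{1,0}\|^2-\|\eta^{0,1}\|^2$.
By Stokes' theorem
\[
q(\eta)=q(\eta-\tilde\nabla\phi)\le\|\eta^{1,0}-\tilde\nabla^{1,0}\phi\|^2
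\]
for all $\phi$.
Hence $q(\eta)\le0$.

Since $a\notin\Z$, the equation $\tilde\nabla P=v\,d\zeta/\zeta$ has a holomorphic solution near $0$, and $P(0)=-v/a$.
Let $\chi$ be a cutoff function equal to $1$ near $0$.
Then $\eta=v\,d\zeta/\zeta-\tilde\nabla(\chi P)$ is closed and square integrable.
For small $\epsilon$, Stokes' theorem gives
\[
0\ge q(\eta)=\int_{|\zeta|>\epsilon}\frac{\sigma(\zeta)}{|\zeta|^{2+2a}}
+\frac14\int_{|\zeta|=\epsilon}\frac{\partial\,\tilde h(P,P)}{\partial|\zeta|}
=\int_{|\zeta|>\epsilon}\frac{\sigma(\zeta)-\sigma(0)}{|\zeta|^{2+2a}}+O(\epsilon^{2-2a}).
\]
The last integral tends to a negative multiple of $(-\Delta)^a\sigma(0)$.

\emph{Step 2.}
Let $\chi_\epsilon$ be a cutoff function of radius $\epsilon$ at $\zeta_H$ and let $\phi$ be a test function.
Then $|(-\Delta)^a(\phi\chi_\epsilon)|\le C\epsilon^2(\epsilon+|\zeta-\zeta_H|)^{-2-2a}$.
Its integral against $\sigma$ is $O(\epsilon^{2(b-tk_H)})$, which tends to $0$ as $k_H<\beta$.
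So $(-\Delta)^a\sigma\ge0$ on all of $\C$ in the sense of distributions.
By the Riesz decomposition theorem \cite[Chapter I]{Lan}, a non-negative function with this property which tends to $0$ at infinity is the potential of a positive measure:
\[
\sigma(\zeta)=\int|\zeta-w|^{2a-2}\,d\mu(w).
\]
Set
\[
\sigma_1(\zeta)=-\frac ba\int\frac{\bar\zeta-\bar w}{\zeta-w}\,|\zeta-w|^{2a-2}\,d\mu(w).
\]
Then $|\sigma_1|\le\frac ba\sigma$ and $\bar\partial\sigma_1=\partial\sigma=\bar\partial(\partial^2\varphi)$ as distributions.
Thus $\partial^2\varphi-\sigma_1$ is entire and tends to $0$ at infinity, so it vanishes.
\end{proof}

\begin{prop}\label{p:flow}
There is an isotopy $(\Phi_t)_{t\in I}$ of $W$-equivariant diffeomorphisms of $M$ with $\Phi_0=\id$ and $r_t\circ\Phi_t=r_0$, such that the norms $\|v\|_t=|d\Phi_t(v)|_{h_t}$ satisfy
\[
\frac{a(t')}{a(t)}\,\|v\|_t\le\|v\|_{t'}\le\|v\|_t\qquad\text{for }t\le t'.
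\]
In the collapsing case there is a constant $C$ such that $\|v\|_t\le C\sqrt{a(t)}\,\|v\|_0$ for all $v$ tangent to the unit sphere.
\end{prop}

\begin{proof}
In the monomial case we keep $\arg z_j$ and replace $|z_j|$ by $(a|z_j|)^{1/a}$.
In the other cases, denote $\partial/\partial t$ at fixed $z$ by a dot, define $\Lambda$ by $\dot h=h(\Lambda\cdot,\cdot)$, and let $\Phi_t$ be the flow of
\[
\xi=-\tfrac12\Lambda E-\tfrac\beta aE .
\]
Since $\dot E=\frac\beta aE$, the function $r$ is constant along the flow.
Differentiating $\nabla h=0$ in $t$ gives $\nabla_v\Lambda=-\omega(v)-\omega(v)^*$.
So, for a vector $v$ carried by the flow,
\begin{equation}\label{e:strain}
\frac d{dt}h(v,v)=h(\Lambda v,v)+2\re h(\nabla_v\xi,v)=\re h(\omega(v)v,E)-\frac\beta a\,h(v,v).
\end{equation}
By Proposition \ref{p:ineq} this lies between $-\frac{2\beta}ah(v,v)$ and $0$, which gives the first inequalities.

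\emph{The flow is complete.}
Otherwise an integral curve accumulates, as $t$ tends to some $t_*\in I$, at a point $p\neq0$ of a mirror.
In the chart at $p$ set $E'=E-E^0$ and $\rho^2=h(E',E')=\sum c_ir_i^2$.
The map $\nabla E'$ is the orthogonal projection onto $\bigoplus_{i\ge1}V_i$, and $h(E^0,E')=0$ for all $t$.
It follows that, along the curve,
\[
\frac d{dt}\rho^2=\re\big(h(\dot E^0,E')+2h(\dot E',E')+h(E^0,\dot E')\big)-\frac{2\beta}a\rho^2 .
\]
The fields $\dot E^0$ and $\dot E'$ are holomorphic and invariant, so the first two terms are $O(\rho^2)$ by Lemma \ref{l:bounded}.
The $V_0$-component of $\dot E'$ is an invariant function vanishing on $V_0$, hence vanishing there to second order.
So the third term is $O(\rho^2)$ too, and $\log\rho$ has bounded derivative.
Next, let $e$ be a vector field which in the chart is a constant vector of $V_0$.
By \eqref{e:product} and Lemma \ref{l:bounded}, $\dot h(E,e)=\partial_t(h(E,e))-h(\dot E,e)-h(E,\dot e)$ is bounded.
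So the $V_0$-coordinate of the curve has bounded derivative as well.
Thus the curve eventually stays in the chart with $\rho$ bounded below, a contradiction.

\emph{The collapsing case.}
By Lemma \ref{l:form} the form $\lambda=h(\cdot,E)=h(\cdot,z)/a$ is analytic up to $t_0$.
In a chart its $V_0$-part is real affine in the $V_0$-coordinate, so $|\lambda|_{h'}$ is bounded by \eqref{e:product}.
Since $\partial(r^2)=\lambda$, the function $\lambda(z)=ar^2$ becomes a constant $c\ge0$ at $t_0$.
If $c$ were zero, $r^2$ would be analytic up to $t_0$.
Its limit would be plurisubharmonic, invariant under scaling, and bounded by \eqref{e:product}.
It would therefore be constant, whereas its complex Hessian is $h_{t_0}\neq0$.
So $c>0$.

The kernel of $h^0$ at $t_0$ is $\C p$, and $\lambda(p)=c$.
Therefore $|v|_{h'}\le C|v|_h$ for $v\in\ker\lambda$ near $(p,t_0)$.
In the chart, $t\omega(v)v$ differs from $t\omega^p(v)v$ by the holomorphic invariant tensor given by the second derivative of $\psi_t$.
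Lemma \ref{l:bounded}, together with Proposition \ref{p:ineq} for the factors $V_i$, now gives
\[
|\lambda(\omega(v)v)|\le C\,h(v,v)\qquad(v\in\ker\lambda).
\]
By compactness and homogeneity this holds on all of $M$ for $t$ near $t_0$.
A vector tangent to a level of $r$ has the form $v=v'+\theta iE$ with $v'\in\ker\lambda$ and $\theta\in\R$, and then $\lambda(\omega(v)v)=\lambda(\omega(v')v')-\frac\beta a\theta^2r^2$.
So \eqref{e:strain} is at most $(C-\frac\beta a)h(v,v)$.
Integrating gives the last assertion.
\end{proof}

\section{Branched covers}\label{sec4}

Let $\hV_t$ be the completion, for the metric $h_t$, of the cover of $M/W$ defined by $A\to G$.
Since $\nabla E=\id$, it is the Euclidean cone over the completion $\Sigma_t$ of the level $r=1$.
By lifting the isotopy of Proposition \ref{p:flow} we regard the $\Sigma_t$ as a single $G$-space $\Sigma$ with invariant length metrics $d_t$.
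They satisfy
\begin{equation}\label{e:metrics}
d_{t'}\le d_t\le\frac{a(t)}{a(t')}\,d_{t'}\quad(t\le t'),\qquad\text{and}\qquad
d_t\le C\sqrt{a(t)}\,d_0\ \text{ in the collapsing case.}
\end{equation}

Call a closed curve \emph{shrinkable} if it is homotopic to a constant through closed curves whose lengths have supremum less than $2\pi$.
The next lemma and its method are due to Bowditch \cite{Bow}.
We include a proof since our spaces are not locally compact.
We use Reshetnyak's majorization theorem \cite{Res}: a closed curve of length $<2\pi$ in a CAT(1) space is the length-preserving image of the boundary of a convex subset of the unit $2$-sphere under a $1$-Lipschitz map of that subset.

\begin{lem}\label{l:bowditch}
Let $X$ be a complete length space whose closed balls of radius at most $\epsilon$ are convex and {\rm CAT(1)}, for some $0<\epsilon<1$.
\begin{enumerate}
\item A shrinkable curve of length $\ell$ contracts through curves of length at most $\ell$.
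\item If all closed curves of length $<2\pi$ are shrinkable, then $X$ is {\rm CAT(1)}.
\end{enumerate}
\end{lem}

\begin{proof}
Consider closed $N$-gons $P$ with sides shorter than $\epsilon/4$, and let $P'$ be the polygon of the midpoints of the sides.
The map $P\mapsto P'$ is continuous.
It increases neither the longest side, nor the length, nor the sum $\mathcal E$ of the squares of the sides.
Let $\mathcal B$ be the open set of polygons having an iterate of length $<\epsilon$.

Say that $P$ \emph{lifts} if it is the image of a polygon with the same side lengths under a $1$-Lipschitz map from a CAT(1) space.
A polygon of length $<\epsilon$ lifts.
If $P'$ lifts, then so does $P$: glue to the sides of the lift the spherical comparison triangles of the corners that were cut off, and apply the gluing theorem \cite[II.11.1]{BH}.
So every member of $\mathcal B$ lifts.

Fix $\ell<2\pi$.
By compactness there is $\delta>0$ such that $\mathcal E(P')\le\mathcal E(P)-\delta$ for all $N$-gons in the $2$-sphere with length in $[\epsilon/2,\ell]$.
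By majorization the same holds for the polygons in $X$ which lift.
Hence the members of $\mathcal B$ of length at most $\ell$ reach length at most $\epsilon/2$ in a bounded number of steps.
So $\mathcal B$ is also closed among the polygons of length at most $\ell$.
Subdividing a homotopy, we see that every sufficiently fine polygon inscribed in a shrinkable curve lies in $\mathcal B$, and thus lifts.
Part (1) follows by majorization.

For (2), let $d(x,y)<\pi$.
Two nearly minimizing polygonal paths from $x$ to $y$ form a polygon which lifts.
The lifted paths are nearly minimizing, hence uniformly close.
So a minimizing sequence converges to a geodesic.
A geodesic triangle of perimeter $<2\pi$ lifts to a geodesic triangle with the same sides, so it satisfies the CAT(1) inequality.
\end{proof}

\begin{prop}\label{p:cover}
Let $W$ be finite and irreducible.
\begin{enumerate}
\item The map $G(Y)\to G$ is injective for all $Y\subset S$.
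\item If $\beta<1$, then $\hV_1$ is a Hermitian vector space on which $G$ acts by the holonomy.
\item $(\Sigma,d_t)$ is {\rm CAT(1)} and $\hV_t$ is {\rm CAT(0)} for all $t\in I$.
\item For every subgroup of $G$, any two fixed points in $\Sigma$ are joined by a path of fixed points.
\end{enumerate}
\end{prop}

\begin{proof}
Consider first the monomial case.
Either $G=W$ and $\hV_t=V$, or $G$ is the wreath product of a cyclic group of order $f(s)$ with the symmetric group and $\hV_t$ is a product of $n$ plane cones of angle $\pi af(s)\ge2\pi$.
This gives (1)--(3).
If $\beta=1$, the angle between two given points of such a cone tends to $0$ as $t\to1$.
So any two points of $\Sigma$ are then at distance $<\pi$ for $t$ near $1$.

We now prove (1)--(3) in the other two cases.
Let $Y\subsetneq S$ and let $p$ be a point of the real chamber with $W_p=W_Y$.
By induction the \emph{model} $V_0\times\prod_i\hV^i_t$ is CAT(0) for $t\in\bar I$.
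The group $G(Y)$ acts faithfully on it.

In the elliptic case take $t=1$.
The holonomy of $s$ has order $f(s)$, so the holonomy factors through $G$.
By (2) for the factors, its composition with $G(Y)\to G$ is the action on the model.
This gives (1).

In the collapsing case $h_{t_0}$ descends to a flat metric on $M/\C^*$.
By \eqref{e:product}, a neighborhood of $[p]$ in $O=\mathbb P(V)/W$ is a quotient of a ball $B_p$ about the apex of the CAT(0) space $(V_0/\C p)\times\prod_i\hV^i_{t_0}$.
Such a ball exists for every $p\neq0$.
By (1) for the factors, each point of $B_p$ has a neighborhood isometric over $O$ to a ball about the center of some $B_{p'}$.
Let $\mathcal G$ be the groupoid of germs of isometries between open subsets of these balls which commute with the maps to $O$.
Its orbit space is the compact space $O$, and each germ between two small balls centered over the same point extends uniquely to these balls.
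So $\mathcal G$ is connected, Hausdorff, complete and non-positively curved.
Such a groupoid is developable \cite[III.$\mathcal G$.2.15]{BH}, so its isotropy groups inject in $\pi_1(\mathcal G)$.
The projection of $M/W$ gives a homomorphism $A\to\pi_1(\mathcal G)$, which kills each $s^{f(s)}$.
The composite $G(Y)\to G\to\pi_1(\mathcal G)$ is the inclusion of $G(Y)$ in the isotropy group at the center of $B_p$.
This gives (1).

By (1) and \eqref{e:product}, away from its apex $\hV_t$ is locally isometric to the models.
So $(\Sigma,d_t)$ is locally CAT(1), with a uniform radius because $G$ acts cocompactly.
Moreover $\Sigma$ is simply connected.
Indeed, loops can be pushed off the branch locus, and $\ker(A\to G)$ is generated by the conjugates of the $s^{f(s)}$, which bound discs transverse to it.
In the elliptic case $(\Sigma,d_1)$ is a complete simply connected manifold of curvature $1$, which gives (2).

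Let $\gamma$ be a closed curve of $d_t$-length $\ell<2\pi$.
It has length at most $\ell$ for all $t'\ge t$, and it is shrinkable for some $t'\ge t$.
In the elliptic case take $t'=1$.
In the collapsing case contract $\gamma$ through curves of bounded $d_0$-length, using inscribed polygons, and take $t'$ near $t_0$.
If $\gamma$ is shrinkable for $t'$, then by Lemma \ref{l:bowditch}\,(1) and \eqref{e:metrics} it is shrinkable for all $t''\in[t,t']$ with $a(t'')/a(t')<2\pi/\ell$.
After finitely many steps it is shrinkable for $t$.
So $(\Sigma,d_t)$ is CAT(1), and its cone is CAT(0) \cite[II.3.14]{BH}.

It remains to prove (4), in all cases.
If $\beta<1$, a fixed set is the unit sphere of a complex subspace of $\hV_1$.
If $\beta\ge1$, two given fixed points are at distance $<\pi$ for some $d_t$, and the unique geodesic between them is fixed.
\end{proof}

From now on $t=0$.
Let $\mathsf C\subset V/W$ be the closed real chamber and let $L$ be its preimage in $\hV_0$.
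Then $L=(G\times\mathsf C)/\!\sim$, where $(g,x)\sim(g',x)$ if $g^{-1}g'\in G_{T(x)}$, and $T(x)\subset S$ is the set of walls through $x$.
The maps $x+iy\mapsto x+i\epsilon y$, $0<\epsilon\le1$, form a $1$-Lipschitz equivariant isotopy of $M$.
As $\epsilon\to0$ their lifts converge to an equivariant $1$-Lipschitz retraction
\[
\re:\hV_0\to L
\]
(compare \cite{All}).
Hence $L$ is convex in $\hV_0$, and it is CAT(0).
Taking products over components, we obtain a CAT(0) cone $L_J$ for every spherical subset $J$ in any Shephard group, and $G(Y)\to G(J)$ is injective for $Y\subset J$.

\section{Standard cosets}\label{sec5}

Now $G$ is an arbitrary Shephard group.
This section proves Theorems \ref{thm:standard} and \ref{thm:four}.

Give $\R^S$ the bilinear form with $(e_s,e_s)=1$ and $(e_s,e_{s'})=-\cos(\pi/m(s,s'))$.
The Davis chamber can be written as
\[
K=\{u\in[0,\infty)^S\mid\Supp(u)\text{ is spherical and }(u,e_s)\le1\text{ for all }s\in S\}.
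\]
It is star-shaped, and the form induces on it Moussong's piecewise Euclidean metric.
Set $T(u)=\{s\mid(u,e_s)=1\}$, which is contained in $\Supp(u)$.
The \emph{Deligne complex} is $D=(G\times K)/\!\sim$, where $(g,u)\sim(g',u)$ if $g^{-1}g'\in G_{T(u)}$.
The coordinates $u_s$ and the support are $G$-invariant functions on $D$.

For $J$ spherical let
\[
N_J=\{v\in[0,\infty)^S\mid J\cup\Supp(v)\text{ is spherical and }(v,e_s)=0\text{ for all }s\in J\}.
\]
The inverse of the Gram matrix of $J$ has non-negative entries.
So $N_J$ is parametrized by the coordinates $v_s\ge0$ with $s\notin J$, and the other coordinates are non-negative linear combinations of these.
It is the cone over the link of $J$ in the nerve of $W$, and it is CAT(0) by Moussong's lemma \cite{Mou}, \cite[Chapter 12]{Dav}.
The points of $K$ near a point $u$ with support $J$ decompose orthogonally as $u+w+v$, with $w\in\R^J$ and $v\in N_J$.
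In the same way, near a point $v$ the cone $N_J$ is the product of a Euclidean space and $N_{J'}$, where $J'=J\cup\Supp(v)$.

\begin{lem}\label{l:convex}
The coordinates are convex along every geodesic of $N_J$.
If they are all non-decreasing along it, then they are all affine.
\end{lem}

\begin{proof}
Use the above product near an interior point of the geodesic.
The Euclidean component is affine.
The component in $N_{J'}$ is either zero or consists of two rays issuing from the apex, so its coordinates are convex.
In the second case some coordinate outside $J'$ decreases to $0$ along the incoming ray.
\end{proof}

\begin{prop}\label{p:deligne}
The complex $D$ is {\rm CAT(0)}, and near a point with support $J$ it is isometric to a neighborhood of a point of $L_J\times\{0\}$ in $L_J\times N_J$.
For $Y\subset S$, the Deligne complex of $G(Y)$ embeds isometrically in $D$.
\end{prop}

\begin{proof}
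By Section \ref{sec4} the groups $G(T(u))$ form a simple complex of groups over $K$, and its direct limit is $G$.
Its local developments are the stated neighborhoods, which are CAT(0).
A non-positively curved simple complex of groups over a simply connected finite complex is developable, with CAT(0) development \cite[II.12.28]{BH}.
This proves the first assertion.
The map in the second is locally the inclusion of $L_J\times N_J^Y$, where $N_J^Y=\{v\in N_J\mid\Supp(v)\subset Y\}$.
This subset is convex by Lemma \ref{l:convex}.
A local isometry between CAT(0) spaces is an isometric embedding \cite[II.4.14]{BH}.
\end{proof}

Let $D_Y$ be the image.
We call $gD_Y$ a \emph{residue} of type $Y$.
Its stabilizer is $gG_Yg^{-1}$, and it contains the vertex $(g',0)$ exactly when $g'\in gG_Y$.
The residues of type $Y$ are the connected components of the set of points whose support lies in $Y$.
A residue containing $(g,u)$ contains $(g,0)$, so residues meet if and only if the corresponding cosets meet.
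Being convex, a non-empty intersection of residues of types $Y$ and $Y'$ is a residue of type $Y\cap Y'$.
Finally $D_{Y\cup Y^\perp}=D_Y\times D_{Y^\perp}$, and the residues in this product are products of residues.
We write $\pi_R$ for the nearest point projection onto a residue $R$.

\begin{lem}\label{l:proj}
If two residues $R$ and $R'$ meet, then $\pi_R(R')\subset R\cap R'$.
\end{lem}

\begin{proof}
Let $Y,Y'$ be the types.
Let $x\in R'\setminus R$, let $y$ be its projection onto $R\cap R'$, and let $J=\Supp(y)$.
Near $y$ the factor $L_J$ lies in $R\cap R'$.
So $[y,x]$ starts along a vector $v\in N_J^{Y'}$ whose projection onto $N_J^{Y\cap Y'}$ is $0$.
Let $w$ be the projection of $v$ onto $N_J^Y$.
The geodesic $[w,v]$ leaves $w$ in the factor $N_{J'}$, where $J'=J\cup\Supp(w)$.
So its initial velocity has non-negative coordinates, and Lemma \ref{l:convex} gives $w_s\le v_s$ for all $s$.
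Hence $w\in N_J^{Y\cap Y'}$, and so $w=0$.
Thus $[y,x]$ makes an angle of at least $\pi/2$ with $R$, and $y=\pi_R(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:standard}]
Part (1) follows from Proposition \ref{p:deligne} by looking at the vertices $(g,0)$.
Part (2) follows from $D_Y\cap D_{Y'}=D_{Y\cap Y'}$.
If $R,R',R''$ meet pairwise and $x\in R'\cap R''$, then $\pi_R(x)$ lies in all three by Lemma \ref{l:proj}.
Part (3) follows by induction on the number of cosets.
\end{proof}

The next lemma is the common ingredient of Theorems \ref{thm:main} and \ref{thm:four}.
It shows that parallel shortest segments force commutation relations.

\begin{lem}\label{l:bridge}
Let $R$ and $R'$ be disjoint residues, and let $B$ be the set of points of $R$ nearest to $R'$.
Then $B$ is non-empty and convex, and there is a spherical set $T$ with the following properties.
\begin{enumerate}
\item $T$ is not contained in the type of $R$.
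\item $B$ lies in a residue of type $T\cup T^\perp$.
\item If a residue contains a shortest segment from $R$ to $R'$, then its type contains $T$.
\end{enumerate}
\end{lem}

\begin{proof}
Geodesics of bounded length cross a bounded number of cells \cite[I.7.28]{BH}.
So we can choose a minimizing sequence of segments which all cross the same sequence of faces of $K$.
Their chains of cells are isometric, so the distance is attained in any one of them.
The set $B$ is convex, and any two shortest segments are opposite sides of a flat rectangle \cite[II.2.12]{BH}.

Let $x\in B$ and $J=\Supp(x)$.
Let $\nu(x)\in\R^S$ be the initial velocity of the coordinates along the unit speed geodesic from $x$ to $\pi_{R'}(x)$.
Near $x$ the factor $L_J$ lies in $R$, so this geodesic starts in the factor $N_J$ and leaves $R$ at once.
Thus $\nu(x)\in N_J$, and its support is not contained in the type of $R$.

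We claim that $\nu$ is constant.
Let $\theta\mapsto x_\theta$ be a geodesic in $B$ starting at $x$, and parametrize the corresponding rectangle by $(\theta,\tau)$, where $\tau$ is the distance to $R$.
Near $(0,0)$ let $v(\theta,\tau)$ be its component in $N_J$.
The map $v$ sends straight lines to geodesics and $(0,0)$ to the apex.
So it is positively homogeneous, and we extend it to the whole quadrant.
For small $\theta>0$ and $s\notin J$ we have
\[
\partial_\tau v_s(\theta,0)=\nu_s(x_\theta)\ge0 .
\]
By Lemma \ref{l:convex} all coordinates of $v$ are therefore non-decreasing in $\tau$, and then affine in $\tau$.
By homogeneity and continuity $v(\theta,\tau)=\theta\,v(1,0)+\tau\,\nu(x)$.
So $\nu(x_\theta)-\nu(x)$ lies in $\R^J$.
It is also orthogonal to $\R^J$, because $J\subset\Supp(x_\theta)$.
Hence it is zero.
So $\nu$ is locally constant on every segment of $B$, which proves the claim.

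Let $T=\Supp(\nu)$.
Then (1) and (3) are clear.
If $s$ is in the support of a point of $B$, then $(\nu,e_s)=0$.
If moreover $s\notin T$, this is a sum of non-positive terms, so $s\in T^\perp$.
Since $B$ is connected, this gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Let $R_i$ be the residue corresponding to $C_i$.
Choose a minimal residue contained in $R_1$ which meets $R_2$ and $R_4$.
After a translation we may assume that it is $D_U$ and that $1\in C_4$.
Choose $g_1\in G_U\cap C_2$ and set $P=D_U\times D_{U^\perp}$.
Then
\[
R_2\cap P=g_1D_{U\cap Y_2}\times D_{U^\perp\cap Y_2},\qquad
R_4\cap P=D_{U\cap Y_4}\times D_{U^\perp\cap Y_4}.
\]
Minimality has two consequences.
\begin{itemize}
\item[(i)] A residue contained in $P$ which meets $R_2$ and $R_4$ has first factor $D_U$.
\item[(ii)] No component of $U$ lies in $Y_2$, for we could delete it from $U$ and from $g_1$.
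\end{itemize}

Suppose that $R_3$ is disjoint from $P$, and apply Lemma \ref{l:bridge} to $(P,R_3)$.
For $i\in\{2,4\}$ let $[x,x']$ be a shortest segment from $P\cap R_i$ to $R_3\cap R_i$.
By Lemma \ref{l:proj} we have $x=\pi_P(x')$ and $x'=\pi_{R_3}(x)$.
So the projection onto $[x,x']$ sends $P$ to $x$ and $R_3$ to $x'$, and $[x,x']$ is a shortest segment from $P$ to $R_3$.
Thus $B$ meets $R_2$ and $R_4$, and $T\subset Y_2$.
By (i) and Lemma \ref{l:bridge}\,(2) we get $U\subset T\cup T^\perp$.
So $U\cap T$ is a union of components of $U$, and it is empty by (ii).
Hence $T\subset U^\perp$, which contradicts Lemma \ref{l:bridge}\,(1).

So $R_3$ meets $P$.
By Theorem \ref{thm:standard}\,(3) the residue $R_3\cap P$ meets $R_2$ and $R_4$.
By (i) it has the form $D_U\times R''$, and in particular $U\subset Y_3$.
The residue $R''$ meets $D_{U^\perp\cap Y_2}$ and $D_{U^\perp\cap Y_4}$.
By Theorem \ref{thm:standard}\,(3) again, it contains a vertex $g_2\in G_{U_2}$, where $U_2=U^\perp\cap Y_2\cap Y_4$.
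We take $U_1=U$ and $g=1$.
\end{proof}

\section{Parabolic subgroups}\label{sec6}

We come to the proof of Theorem \ref{thm:main}.
Call two residues \emph{parallel} if they can be written as $gD_Z$ and $gg_0D_{Z'}$, where $g_0$ is a ribbon from $Z$ to $Z'$.
Since $G_Zg_0=g_0G_{Z'}$, this is an equivalence relation, and parallel residues have the same stabilizer.
A ribbon from $Z$ is also a ribbon from each subset of $Z$.
So, if $Q$ and $Q'$ are parallel, every residue contained in $Q$ is parallel to one contained in $Q'$.

Say that a pair of residues $(R,R')$ is \emph{good} if there are parallel residues $Q\subset R$ and $Q'\subset R'$ whose stabilizer is $\Stab(R)\cap\Stab(R')$.
We will show that every pair is good.
The first lemma is an induction along a fixed path, of the kind used in \cite{God} and \cite{CMV}.

\begin{lem}\label{l:chain}
Let $R_0,\dots,R_k$ be residues, all invariant under $\Stab(R_0)\cap\Stab(R_k)$.
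Assume that consecutive terms are nested or parallel, and that every pair of residues contained in a single $R_j$ is good.
Then $(R_0,R_k)$ is good.
\end{lem}

\begin{proof}
We construct parallel residues $Q_j\subset R_0$ and $Q'_j\subset R_j$ with stabilizer $\bigcap_{i\le j}\Stab(R_i)$, starting from $Q_0=Q_0'=R_0$.
If $R_j$ and $R_{j+1}$ are parallel, we transport $Q'_j$ into $R_{j+1}$.
If they are nested, then $(Q'_j,R_{j+1})$ is good.
This gives a residue in $Q'_j$ with the required stabilizer, parallel to some $Q'_{j+1}\subset R_{j+1}$, and we transport it into $Q_j$.
For $j=k$ the stabilizer is $\Stab(R_0)\cap\Stab(R_k)$.
\end{proof}

To a point $x=(g,u)$ of $D$, or of $L_S$ when $S$ is spherical, we attach the residue $R(x)=gD_{T(u)}$.
Its stabilizer is the stabilizer of $x$, and every residue of spherical type has this form.
For $y$ near $x$ we have $R(y)\subset R(x)$.
So a path from $x$ to $x'$ gives a finite sequence from $R(x)$ to $R(x')$ in which consecutive terms are nested, and each term is attached to a point of the path.

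\begin{lem}\label{l:spherical}
If $S$ is spherical, then every pair of residues is good.
\end{lem}

\begin{proof}
We argue by induction on $|S|$.
If $S$ is not connected we treat each factor separately.
So assume that $S$ is connected.
The pair $(R,R')$ is clearly good if $R$ or $R'$ equals $D$.
Otherwise $R=R(x)$ and $R'=R(x')$ with $x,x'\in L\cap\Sigma$.
Let $H=\Stab(R)\cap\Stab(R')$.
On the set of proper $H$-invariant residues consider the equivalence relation generated by nesting and parallelism.
By Lemma \ref{l:chain} and induction, it is enough to show that $R$ and $R'$ are equivalent.

Multiplication by $e^{i\theta}$ lifts to a flow on $\Sigma$ commuting with $G$.
For $y$ in the open chamber, the path $e^{i\theta}y$, $0\le\theta\le\pi$, represents $\Delta_S$ in $\pi_1(M/W)$ \cite{Del}.
So $R(y)$ and $R(e^{i\pi}y)$ are parallel for every $y\in L\cap\Sigma$.

Let $z\in\Sigma$ be fixed by $H$.
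Consider the residues $R(\re(e^{i\theta}z))$, for all $\theta\in\R$ such that this real part is not the apex.
They are proper and $H$-invariant, and they are all equivalent.
Indeed, if the real part never reaches the apex, it describes a path.
If it does, the orbit of $z$ contains a point $y\in L$, and the residues are the $R(e^{ij\pi}y)$ with $j\in\Z$.
So $z$ determines an equivalence class.
This class is locally constant on the fixed set of $H$, because $\re$ is continuous.
By Proposition \ref{p:cover}\,(4) the points $x$ and $x'$ determine the same class.
\end{proof}

\begin{lem}\label{l:points}
In any Shephard group, every pair of residues of spherical type is good.
\end{lem}

\begin{proof}
Write the residues as $R(x)$ and $R(x')$ with $x,x'\in D$.
The intersection of their stabilizers fixes the geodesic $[x,x']$.
Apply Lemmas \ref{l:chain} and \ref{l:spherical} to the sequence given by this geodesic.
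\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R,R'$ be residues and let $H=\Stab(R)\cap\Stab(R')$.
We first show that $(R,R')$ is good.
Choose a minimal $H$-invariant residue contained in $R$.
After a translation it is $D_U\times D_{U_0}$, where $U_0\subset U^\perp$ is spherical and no component of $U$ is spherical.
Set $P=D_U\times D_{U^\perp}$.
By minimality, every $H$-invariant residue contained in $P$ has first factor $D_U$.

Suppose that $R'$ is disjoint from $P$, and apply Lemma \ref{l:bridge} to $(P,R')$.
The set $B$ is $H$-invariant, and so is the smallest residue containing it.
This residue has first factor $D_U$, so $U\subset T\cup T^\perp$ by Lemma \ref{l:bridge}\,(2).
Then $U\cap T$ is a spherical union of components of $U$, so it is empty.
Hence $T\subset U^\perp$, which contradicts Lemma \ref{l:bridge}\,(1).

So $R'$ meets $P$, and $R'\cap P=D_U\times R''$ for some residue $R''\subset D_{U^\perp}$.
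Let $H_0$ be the projection of $H$ to $G_{U_0}$.
It preserves $R''$, and it fixes the point $x\in D_{U_0}$ with $R(x)=D_{U_0}$.
So it fixes $x'=\pi_{R''}(x)$.
By Lemma \ref{l:points}, applied in $G_{U^\perp}$, there are parallel residues $Q_0\subset D_{U_0}$ and $Q_0'\subset R(x')\subset R''$ whose stabilizer contains $H_0$.
The ribbons of $G_{U^\perp}$ commute with $U$, so $Q=D_U\times Q_0\subset R$ and $Q'=D_U\times Q_0'\subset R'$ are parallel.
Their stabilizer contains $H$, and it is contained in both $\Stab(R)$ and $\Stab(R')$.
So it equals $H$, and the pair is good.

Now take $R=D_Y$ and $R'=gD_{Y'}$.
Write $Q=g_1D_Z$ and $Q'=g_1g_0D_{Z'}$, where $g_1\in G_Y$, $Z\subset Y$, $Z'\subset Y'$, and $g_0$ is a ribbon from $Z$ to $Z'$.
Then $g_1g_0\in gG_{Y'}$.
Hence $g_0\in G_Y\,g\,G_{Y'}$ and
\[
G_Y\cap g_0G_{Y'}g_0^{-1}=g_1^{-1}Hg_1=G_Z.\qedhere
\]
\end{proof}

\end{document}
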